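\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\norm}[1]{\|#1\|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}
\newtheorem{corr}{Corollary}
\newtheorem{lemma}{\sc Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rema}{\sc Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Positive Lyapunov exponents in the energy--coupling plane]{Density of positive Lyapunov exponents in the energy--coupling plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U,V$ be bounded measurable functions over an arbitrary invertible ergodic system, and suppose that the distribution of $V$ has no atoms. We prove that for all $\lambda$ outside a set of zero capacity, the Schr\"odinger operator with potential $U+\lambda V$ has positive Lyapunov exponent on a dense set of energies. The same holds in explicit two-parameter families of $SL(2,\RR)$ cocycles. Thus Avila's density theorem, which uses a dense space of perturbations, is already true in planes. As an application, every non-constant analytic quasiperiodic potential with a Diophantine frequency vector, in any dimension, has Cantor spectrum at all small couplings outside a set of zero capacity.
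\end{abstract}

\maketitle

\section{Introduction and main results}

Let $f$ be an invertible ergodic measure preserving transformation of a probability space $(X,\mu)$. A bounded measurable map $A:X\to SL(2,\CC)$ defines a cocycle over $f$, whose Lyapunov exponent is
$$L(A)=\lim_{n\to\infty}\frac1n\int\log\norm{A(f^{n-1}x)\cdots A(x)}\,d\mu(x).$$
We keep the base fixed and ask which perturbations of a real cocycle are enough to make $L$ positive.

For independent products (Furstenberg \cite{Fu}) and for H\"older cocycles over hyperbolic systems (Viana \cite{Vi}), a zero exponent is exceptional. Over a Diophantine rotation, KAM theory produces zero exponents on sets of parameters of positive measure \cite{El}. For a general base the natural goal is therefore density. It was obtained in the continuous category by Avila and Damanik \cite{AD}, and in all usual regularity classes by Avila \cite{Av}. D.~Xu \cite{Xu} extended Avila's theorem to symplectic cocycles and to operators on the strip.

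The theorems of \cite{Av,Xu} concern \emph{ample} classes, in which the allowed perturbations are dense among all continuous ones. This is essential to their proofs. Positivity comes from approximation by cocycles with finitely many values, to which a theorem of Kotani \cite{K2} applies, and it is then carried to smoother classes by analyticity. The method gives no information on a prescribed finite-dimensional family, such as the multiples $\lambda V$ of one potential. Accordingly, Avila's result on segments of potentials \cite[Theorem 5]{Av} takes density in the corresponding part of the energy--coupling plane as a hypothesis. We prove that this hypothesis holds as soon as the direction of the segment has no atoms.

\subsection{Main result for $SL(2,\RR)$ cocycles}

\begin{definition}
A bounded measurable $V:X\to\RR$ is \emph{diffuse} if $\mu\{V=c\}=0$ for every $c\in\RR$. A property holds for \emph{quasi-every} $\lambda\in\RR$ if it holds outside a countable union of compact sets of zero logarithmic capacity. Such a union is meager and has Hausdorff dimension zero.
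\end{definition}

Put
$$S(t)=\begin{pmatrix}t&-1\\1&0\end{pmatrix},\qquad
P(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-t&1\end{pmatrix}=-S(t)^2 .$$

\begin{thm}\label{main}
Let $A:X\to SL(2,\RR)$ be bounded and measurable, with $A_{11}\ne0$ almost everywhere, and let $V$ be diffuse. Then for quasi-every $\lambda$, the set of $E$ such that $L\big(A\cdot P(E-\lambda V)\big)>0$ is dense in $\RR$.
\end{thm}

\begin{rema}
Any $A$ satisfies the condition on $A_{11}$ after multiplication by almost every constant rotation. If $X\subset\RR^N$ is compact and $\mu$ has no atoms, then almost every linear function is diffuse. Both facts follow from Fubini's theorem. Since $P(0)$ is the identity, Theorem \ref{main} contains the density of positive exponents in the H\"older, smooth and analytic classes, for every non-atomic ergodic measure on a compact manifold.
\end{rema}

\subsection{Stochastic Schr\"odinger operators}

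For bounded measurable $U,V:X\to\RR$ and $\lambda\in\RR$, consider on $\ell^2(\ZZ)$ the operators
\begin{equation}\label{op}
(H_{\lambda,x}\psi)_n=\psi_{n+1}+\psi_{n-1}+(U+\lambda V)(f^nx)\,\psi_n .
\end{equation}
Write $L(E,\lambda)$ for the Lyapunov exponent of $S(E-U-\lambda V)$, and $N(E,\lambda)$ for the integrated density of states. We refer to \cite{Da} for the standard facts about these operators.

\begin{thm}\label{mainsch}
If $V$ is diffuse, then for quasi-every $\lambda$ the set $\{E:L(E,\lambda)>0\}$ is dense in $\RR$.
\end{thm}

No regularity, mixing or arithmetic condition is assumed. If $\mu$ is a volume on a compact connected analytic manifold, every non-constant analytic $V$ is diffuse. In particular, over any ergodic volume preserving diffeomorphism of a torus, positive exponents are dense among the trigonometric polynomials of any fixed positive degree.

Theorem \ref{mainsch} comes from a description of the open regions of zero exponent, which is valid for every $V$. Let $\Omega$ be the interior of $\{(E,\lambda)\in\RR^2:L(E,\lambda)=0\}$.

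\begin{thm}\label{bands}
Let $U,V$ be bounded and measurable. Every connected component of $\Omega$ is a band
$$\{(E,\lambda):\lambda\in\RR,\ E_-(\lambda)<E<E_+(\lambda)\}$$
over the whole real line, with Lipschitz edges $E_-<E_+$. Moreover:
\begin{enumerate}
\item $N(E_\pm(\lambda),\lambda)=N_\pm$ does not depend on $\lambda$, and $N_-<N_+$;
\item $E_\pm(\lambda)/\lambda$ have a common limit $c$ as $\lambda\to+\infty$, and $\mu\{V=c\}\ge N_+-N_-$;
\item almost every orbit visits $\{V=c\}$ with bounded gaps.
\end{enumerate}
\end{thm}

So an open set of zero exponents, however small, survives at all couplings, as it does for a periodic potential. Equality holds in (2) when $U=0$ and $V$ is periodic with distinct values along a period.

\begin{corr}\label{cantor}
Let $f(x)=x+\alpha$ be an ergodic translation of $\TT^d$, $d\ge1$, let $U=0$, and let $V$ be any non-constant real analytic function.
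\begin{enumerate}
\item For quasi-every $\lambda\in\RR$, the absolutely continuous spectrum is nowhere dense.
\item If $\alpha$ is Diophantine, there is $\lambda_0>0$ such that the spectrum is a Cantor set for quasi-every $\lambda\in(-\lambda_0,\lambda_0)$.
\end{enumerate}
Statement (2) also holds for every diffuse $V\in C^k(\TT^d)$, if $k$ is large in terms of $\alpha$.
\end{corr}

Cantor spectrum at small coupling is known for generic potentials \cite{El,Pu}; here both the potential and the frequency are prescribed. For $d\ge2$ the restriction to small $\lambda$ cannot be removed \cite{GSV}. For $d=1$ much more is known, see \cite{AJ,GJY,HSY,WX}. In particular, Y.~Wang and J.~Xu \cite{WX} recently obtained Cantor spectrum at all nonzero couplings for generic and prevalent one-frequency potentials.

\subsection{Main difficulty, new ingredients and some remarks}

Kotani theory \cite{K1,Si} shows that the $m$-functions continue analytically through $\Omega$. The difficulty is at the boundary of $\Omega$. An edge of $\Omega$ need not be the edge of a spectral gap, so gap labelling does not apply to it. A priori, spectrum of another type could invade the band as $\lambda$ moves, until the band disappears. Statement (1) of Theorem \ref{bands} excludes this.

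To prove it we complexify $E$ and $\lambda$ together. The $m$-functions are then holomorphic on two opposite wedges joined along $\Omega$. This configuration is classical in quantum field theory. The continuation we need is a form of the double cone theorem of Borchers and Vladimirov (see \cite{Bo}) and of the Jost--Lehmann--Dyson domain (see \cite{BMS}), and we include short proofs. The new step is Lemma \ref{key}. If $N$ varied along an edge, then one of two Weyl solutions would decay for $\Im\lambda>0$, and the other for $\Im\lambda<0$. They differ by a polynomial, so they have the same singularities. Subharmonicity in $\lambda$ then shows that these singularities are absent, and so the edge was not an edge. Edges of square root type need a separate maximum principle argument.

We mention the limits of the results. Exceptional couplings do occur, for instance $\lambda=\lambda_1$ when $U=-\lambda_1V$; see also the examples announced by Argentieri and Avila, reported in \cite{WX}. For $U=0$ we expect that $\Omega\ne\emptyset$ forces $V$ to be periodic, but we do not prove it. In view of \cite{K2} and Theorem \ref{bands}, the remaining case is that of a potential with infinitely many values, one of which recurs with bounded gaps. (For compactly supported potentials on the line, absence of reflection as a function of the coupling was studied in \cite{KS}.) Finally, we do not treat the strips of \cite{Xu}. There Theorem \ref{bands} is false: for $U=0$ and $V=\operatorname{diag}(1,-1)$, the set $\Omega$ is a square.

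\subsection{The structure of the paper}

Section \ref{sec m} introduces the $m$-functions and the complexified rotation function $\rho$. Section \ref{sec kotani} continues them through $\Omega$, and Section \ref{sec geom} continues them to a much larger domain. Section \ref{sec key} is the heart of the paper: it shows that $\rho$ is constant along the edges of $\Omega$. Theorem \ref{bands} is proved in Section \ref{sec bands}, and the other results in Section \ref{sec rest}. The potential theory we use can be found in \cite{Ra}.

\section{The $m$-functions and complexification of the Lyapunov exponent}\label{sec m}

\subsection{A common setting}

To treat Theorems \ref{main} and \ref{mainsch} together, we let the parameters act only at some of the sites. Let $W:X\to\{0,1\}$ be measurable, and assume that for some $n_0$,
\begin{equation}\label{W}
\text{for every $x$ there is $0\le j<n_0$ with } W(f^jx)=W(f^{j+1}x)=1 .
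\end{equation}
Let $t=W(E-\lambda V)-U$. From now on $L(E,\lambda)$ is the exponent of $S(t)$, and $\Omega$ is the interior in $\RR^2$ of its real zero set. The operators \eqref{op} correspond to $W=1$. The function $L$ is non-negative and plurisubharmonic on $\CC^2$, as a decreasing limit of plurisubharmonic functions. We discard invariant null sets of $X$ when convenient.

Rescaling $\lambda$, we assume $|V|\le1/2$. We identify $(E,\lambda)$ with $z=(z_1,z_2)=(E-\lambda,E+\lambda)$, so that
$$t(z,x)=w_1(x)z_1+w_2(x)z_2-U(x),\qquad w_{1,2}=W\,\frac{1\pm V}{2}\ge\frac W4 .$$
Let $\HH$ be the upper half plane, let $\cT=\HH^2\cup(-\HH^2)$ in the coordinates $z$, and put
$$T_n(z,x)=S(t(z,f^nx))\cdots S(t(z,fx)).$$

\subsection{The functions $m^\pm$, $g$ and $\rho$}

Consider the equation
\begin{equation}\label{ric}
m(fx)=-t(z,fx)-\frac1{m(x)} .
\end{equation}
Its solutions describe invariant directions:
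\begin{equation}\label{inv}
T_n(z,x)\begin{pmatrix}-m(x)\\1\end{pmatrix}=\prod_{k=0}^{n-1}\big(-m(f^kx)\big)\cdot\begin{pmatrix}-m(f^nx)\\1\end{pmatrix}.
\end{equation}

\begin{lemma}\label{exist}
For $z\in\HH^2$, equation \eqref{ric} has solutions $m^\pm(z,x)\in\pm\HH$ which are holomorphic in $z$. They stay in compact subsets of $\pm\HH$, uniformly in $x$ and locally uniformly in $z$.
\end{lemma}

\begin{proof}
If $\Im t\ge0$, the map $m\mapsto-1/(t+m)$ sends $\HH$ into itself. The composition of two such maps with $\Im t>0$ has relatively compact image. By \eqref{W}, any $n_0+1$ consecutive maps along an orbit send $\HH$ into a fixed compact set, so they contract the hyperbolic metric uniformly. Composing along the future of $x$ and passing to the limit gives $m^+$. The inverse maps $m\mapsto-t-1/m$ act in the same way on $-\HH$, and composing them along the past gives $m^-$.
\end{proof}

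We extend $m^\pm$ to $-\HH^2$ by the rule
\begin{equation}\label{sym}
m^{\mp}(z,x)=\overline{m^\pm(\bar z,x)} .
\end{equation}
Thus on all of $\cT$, the sign records the half plane in which the function takes its values. Define
$$g=\frac1{m^--m^+}\in\HH,\qquad \rho(z)=-i\int\log m^+(z,x)\,d\mu(x),$$
with the principal logarithm. Then $0<\Re\rho<\pi$.

\begin{definition}
Let $\cD$ be a domain in $\CC^2$, or in a complex line $\lambda=\lambda_0\in\RR$, which meets $\cT$ and is invariant under conjugation. We call $\cD$ \emph{admissible} if for almost every $x$ there is a holomorphic map $\cD\to\HH$ which agrees with $m^+(\cdot,x)$ on $\cD\cap\cT$. We denote it again by $m^+$, and define $m^-,g,\rho$ on $\cD$ by the formulas above.
\end{definition}

\begin{lemma}\label{adm}
The following hold on $\cT$ and on every admissible domain.
\begin{enumerate}
\item The functions $m^\pm$ solve \eqref{ric}, and stay in compact subsets of $\pm\HH$, uniformly in $x$ and locally uniformly in $z$.
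\item For almost every $x$, $\frac1n\sum_{k=0}^{n-1}\log|m^\pm(z,f^kx)|\to\mp\Im\rho(z)$ locally uniformly in $z$.
\item $L=|\Im\rho|$, and $L=0$ at every real point of the domain.
\item $\rho$ is holomorphic, and $d\rho=F_1\,dz_1+F_2\,dz_2$, where $F_j=-i\int w_jg\,d\mu$. In particular $\Re F_j>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows from Lemma \ref{exist}, the identity theorem and the Schwarz lemma. By \eqref{ric},
\begin{equation}\label{wr}
(m^+-m^-)\circ f=\frac{m^+-m^-}{m^+m^-}.
\end{equation}
Hence $\int\log|m^-|\,d\mu=-\int\log|m^+|\,d\mu=\Im\rho$. Birkhoff's theorem gives the convergence in (2) on a countable dense set of $z$. The averages are locally bounded and harmonic, so the convergence is locally uniform.

By \eqref{inv} and (1), the cocycle is boundedly conjugate to $\operatorname{diag}(-m^+,-m^-)$, so $L=|\Im\rho|$. At a real point $|m^+|=|m^-|$ by \eqref{sym}, and so $\Im\rho=0$.

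For (4), denote a derivative in the parameter by a dot, and let $\phi=\dot m^+/(m^+-m^-)$. Differentiating \eqref{ric} and dividing by \eqref{wr} gives $\phi\circ f=(\dot t\,g)\circ f+(m^-/m^+)\phi$. Integration yields $\int\dot m^+/m^+\,d\mu=\int\dot t\,g\,d\mu$.
\end{proof}

When $W=1$, $\lambda\in\RR$ and $E\in\HH$, the function $g$ is the diagonal Green function of \eqref{op}, and $\Re\rho$ has boundary values $\pi N$ on the real axis.

\section{A Kotani theoretic continuation}\label{sec kotani}

For a bounded open interval $I$, let $D_I=\HH\cup I\cup(-\HH)$. The first lemma is Kotani's theorem. We repeat the argument of \cite{K1,Si} in order to cover the weight $W$.

\begin{lemma}\label{kotani}
Let $\lambda\in\RR$. Then $L(\cdot,\lambda)=0$ on $I$ if and only if $D_I\times\{\lambda\}$ is admissible. The set $\Lambda_I$ of such $\lambda$ is closed.
\end{lemma}

\begin{proof}
One implication is Lemma \ref{adm}(3). For the other, work at the energy $E+i\eta$ with $\eta>0$, and put $n_\pm=|\Im m^\pm|\pm\eta W/2>0$. Take imaginary parts in \eqref{ric}, then logarithms, and integrate. For both signs we get
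$$2\Im\rho=\int\log\frac{n_\pm+\eta W/2}{n_\pm-\eta W/2}\,d\mu\ \ge\ \eta\int\frac W{n_\pm}\,d\mu .$$
In particular $L=\Im\rho$, and Lemma \ref{adm}(4) gives $\partial_\eta L=\int W(n_++n_-)|g|^2\,d\mu$. Where $W=1$, we have
$$\frac1{n_+}+\frac1{n_-}-4(n_++n_-)|g|^2=\Big(\frac1{n_+}+\frac1{n_-}\Big)|g|^2\,\big|m^+-\overline{m^-}+i\eta\big|^2 ,$$
and $1/n_++1/n_-\ge4|g|$. Therefore
\begin{equation}\label{kot}
\int W\,\frac{|m^+-\overline{m^-}+i\eta|^2}{|m^+-m^-|^3}\,d\mu\le\frac L\eta-\partial_\eta L .
\end{equation}
By upper semicontinuity, the harmonic function $L$ tends to $0$ on $I$. By reflection, the right side of \eqref{kot} tends to $0$ with $\eta$ for each $E\in I$. For each $x$, the functions $m^\pm$ have finite nonzero boundary values at almost every $E$. By Fatou's lemma, Fubini's theorem and \eqref{sym},
$$m^+(E+i0,\lambda,x)=m^+(E-i0,\lambda,x)$$
for almost every $(E,x)\in I\times\{W=1\}$. By \eqref{ric} this holds for almost every $(E,x)\in I\times X$. By Morera's theorem, the bounded function $(m^+-i)/(m^++i)$ is holomorphic on $D_I$. Its modulus is less than $1$ by the maximum principle. This proves admissibility.

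By Montel's theorem, admissibility of $D_I\times\{\lambda\}$ passes to limits in $\lambda$.
\end{proof}

We pass to two variables by a standard argument on separate analyticity, which goes back to Bernstein (see \cite{Sic}).

\begin{lemma}\label{cross}
Let $\Lambda\subset\Lambda_I$ be a compact set of positive capacity, let $\lambda_0$ be a regular point of $\Lambda$, and let $E_0\in I$. Then some ball in $\CC^2$ centered at $(E_0,\lambda_0)$ is admissible. In particular $(E_0,\lambda_0)\in\Omega$.
\end{lemma}

\begin{proof}
Let $\Lambda'\subset\Lambda$ be countable and dense, and take $x$ such that $m^+(\cdot,\lambda,x)$ extends to $D_I$ for all $\lambda\in\Lambda'$. Let $F=(m^+-i)/(m^++i)$ and $R>\max_\Lambda|\lambda|$. Then $F$ is holomorphic for $|\lambda|<R<\Im E$. Choose a conformal map $\chi$ from the unit disc onto $D_I$ with $\chi(0)=2Ri$, and $0<r<1$ such that $\Im\chi(s)>R$ for $|s|\le r$. Expand
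$$F(\chi(s),\lambda)=\sum_{n\ge0}c_n(\lambda)s^n .$$
The $c_n$ are holomorphic and bounded by $r^{-n}$ on $|\lambda|<R$. They are bounded by $1$ on $\Lambda'$, and so on $\Lambda$. By the two constants theorem $|c_n(\lambda)|\le r^{-n\omega(\lambda)}$, where $\omega$ is the harmonic measure of the circle $|\lambda|=R$ in the disc minus $\Lambda$, extended by $0$ on $\Lambda$. Regularity means that $\omega(\lambda)\to0$ as $\lambda\to\lambda_0$. So the series defines a holomorphic function $\tilde F$ on a ball around $(E_0,\lambda_0)$, with $|\tilde F|\le C$. The ball and $C$ do not depend on $F$ or $x$.

The same bound applies to all powers of $F$, so $|\tilde F|\le1$. The intersections of the ball with $\pm\HH^2$ are convex. On them $\tilde F=F$ along the lines $\lambda\in\Lambda'$, which accumulate on $\lambda=\lambda_0$. Hence $\tilde F=F$ on these intersections, and $|\tilde F|<1$ on the ball. The last assertion follows from Lemma \ref{adm}(3).
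\end{proof}

A compact set of positive capacity has regular points, and all points of a closed interval are regular. We draw two conclusions. First, letting $I$ run over the intervals with rational endpoints,
\begin{equation}\label{qe}
\Omega=\emptyset\ \Longrightarrow\ \{E:L(E,\lambda)>0\}\text{ is dense for quasi-every }\lambda .
\end{equation}
Second, $\Omega$ is covered by countably many admissible balls with real centers. Let $\cO$ be the algebra of functions holomorphic on the union of $\cT$ and these balls. For almost every $x$ we have $m^+\in\cO$, and $1/(m^+-a)\in\cO$ whenever $\Im a\le0$. It follows that a conjugation invariant domain which meets $\cT$ is admissible as soon as all functions of $\cO$ extend to it from $\cT$.

\section{Geometry of the domain of holomorphy}\label{sec geom}

For points of $\RR^2$ in the coordinates $z$, write $q<p$ if $q_1<p_1$ and $q_2<p_2$, and call $\{z\in\RR^2:q<z<p\}$ the rectangle between $q$ and $p$. Fix $q\in\Omega$ and introduce the coordinates
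$$\zeta_j=\frac1{q_j-z_j},\qquad j=1,2 .$$
This change preserves $\pm\HH^2$. It maps the quadrant $\{z>q\}$ onto $\{\zeta<0\}$, preserving the order.

\begin{lemma}\label{cone}
Suppose $q<p$ and the closed segment from $q$ to $p$ lies in $\Omega$. Then every $F\in\cO$ extends holomorphically from $\cT$ to
$$Q_p=\{\zeta\in\CC^2:\Re\zeta+\tau\Im\zeta<\zeta(p)\text{ for some }\tau\in\RR\}.$$
In particular, the rectangle between $q$ and $p$ lies in $\Omega$.
\end{lemma}

\begin{proof}
Use the coordinates $\xi_j=(z_j-q_j)/(p_j-z_j)$, which also preserve $\pm\HH^2$. The segment becomes the ray $\xi_1=\xi_2\in[0,\infty]$. Since $\zeta_j(p)-\zeta_j$ is a positive multiple of $1/\xi_j$,
$$Q_p=\{|\arg\xi_1|<\pi,\ |\arg\xi_2|<\pi,\ |\arg\xi_2-\arg\xi_1|<\pi\}.$$
Given $\xi\in Q_p$, let $\sigma=\xi_2/\xi_1$. These inequalities allow us to choose $\theta_-<\arg\xi_1<\theta_+$ such that $\pm\theta_\pm$ and $\pm(\theta_\pm+\arg\sigma)$ lie in $(0,\pi)$. Let $Z=\{s:\theta_-<\arg s<\theta_+\}$ and put
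$$\tilde F(\xi)=\frac1{2\pi i}\int_{\partial Z}F(s,\sigma s)\,\frac{1+\xi_1}{(s-\xi_1)(1+s)}\,ds .$$
On the two rays of $\partial Z$, the point $(s,\sigma s)$ lies in $\cT$. As $s\to0$ or $\infty$ it tends to $q$ or $p$, so $F$ stays bounded. By Cauchy's theorem $\tilde F$ does not depend on the choice of $\theta_\pm$, and it is holomorphic on $Q_p$.

For $\sigma=1$, the closure of $Z$ in the Riemann sphere is mapped by $s\mapsto(s,\sigma s)$ into the domain of $F$. By compactness the same is true for $\sigma$ near $1$, and then $\tilde F=F$ by Cauchy's formula. So $\tilde F=F$ on both components of $\cT$. Thus $Q_p$ is admissible, and $L=0$ at its real points, which form the rectangle.
\end{proof}

Let $B\subset\{\zeta<0\}$ be the union of all rectangles with lower vertex $q$ that are contained in $\Omega$, written in the coordinates $\zeta$. It is open, and with each point it contains all smaller points. Put
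\begin{equation}\label{E}
\cE=\{\zeta\in\CC^2:\Re\zeta+\tau\Im\zeta\in B\text{ for some }\tau\in\RR\}.
\end{equation}

\begin{lemma}\label{convex}
The domain $\cE$ is admissible, and $B$ is convex. No point of $\partial B\cap\{\zeta<0\}$ belongs to $\Omega$.
\end{lemma}

\begin{proof}
Lemma \ref{cone} applies to every $p$ with $\zeta(p)\in B$, and $\cE$ is the union of the corresponding convex sets $\{\Re\zeta+\tau\Im\zeta<\zeta(p)\}$. Any two of them meet in a convex open set which contains real points, and hence meets $\HH^2$. So the extensions agree, and $\cE$ is admissible.

Bochner's tube theorem \cite[Theorem 2.5.10]{Ho} says that, for $B$ open and connected, every function holomorphic on $B+i\RR^2$ extends to $\operatorname{conv}(B)+i\RR^2$. Since $B+i\RR^2\subset\cE$, the larger tube is admissible, and so $\operatorname{conv}(B)\subset\Omega$. This set is open and contains with each point all smaller points. Hence it equals $B$.

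If $\zeta(p)\in\partial B\cap\{\zeta<0\}$, then the rectangle between $q$ and $p$ lies in $\Omega$. If also $p\in\Omega$, the segment from $q$ to $p$ can be prolonged inside $\Omega$. Lemma \ref{cone} then gives $\zeta(p)\in B$, a contradiction.
\end{proof}

Write $\zeta=(u-v,u+v)$. Then
$$B=\{(u,v)\in\RR^2:u<\varphi(v)\},$$
where $\varphi$ is concave and $1$-Lipschitz, and $\varphi(v)\le-|v|$. The part of $\partial B$ in $\{\zeta<0\}$ is given by $\varphi(v)<-|v|$. On $B$ the function $\rho$ is real, and the $F_j$ are positive.

\section{The fibered rotation function on the boundary}\label{sec key}

The aim of this section is the following theorem.

\begin{thm}\label{flux}
Let $J$ be a compact interval on which $\varphi(v)<-|v|$. Then $\rho(\varphi(v)-s,v)$ converges uniformly on $J$ as $s\downarrow0$, and its limit $r(v)$ is constant.
\end{thm}

We work in a compact neighborhood in $\CC^2$ of the graph of $\varphi|_J$, on which $\zeta_1\zeta_2\ne0$. There the matrices $T_n$ are holomorphic in $(u,v)$, and for some $C_0>0$,
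\begin{equation}\label{C0}
\norm{T_n^{\pm1}}\le e^{C_0n},\qquad L\le C_0 .
\end{equation}
At the points of $\cE$ in this neighborhood,
$$\partial_u\rho=F_1/\zeta_1^2+F_2/\zeta_2^2,\qquad\text{so}\qquad|\partial_u\rho|\le C\Phi,\quad\Phi:=|F_1|+|F_2| .$$
In Subsections \ref{sub est} and \ref{sub key}, the constants $C$ depend only on the cocycle, $q$ and $J$.

\subsection{Boundary behavior of $\rho$}\label{sub est}

For real $v$, the slice of $\cE$ is $\CC\setminus[\varphi(v),\infty)$. In the variable $k=\sqrt{\varphi(v)-u}$, each $F_j$ has positive real part on the right half plane and is real for real $k$. So its Herglotz representation reads
$$F_j=a_jk+\int_{[0,\infty)}\frac{k}{k^2+s^2}\,d\sigma_j(s),\qquad a_j\ge0,\ \sigma_j\ge0 .$$
Hence $kF_j$ is non-decreasing for $k>0$, and so
$$\gamma(v,s):=\sqrt s\;\Phi(\varphi(v)-s,v)$$
is non-decreasing in $s>0$. In particular it is bounded for $v\in J$ and $s\le1$. The representation also gives
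\begin{equation}\label{sector}
\Phi(\varphi(v)-s,v)\le C\gamma(v,|s|)\,|s|^{-1/2}\qquad\text{for complex $s$ with }|\arg s|\le3\pi/4 .
\end{equation}
Integrating in $u$, we see that $r(v)$ exists as a uniform limit, and so is continuous. We also see that the limit
\begin{equation}\label{b}
b(v)=\lim_{s\downarrow0}\frac{r(v)-\rho(\varphi(v)-s,v)}{\sqrt s}\ \ge0
\end{equation}
exists, and that $b(v)=0$ if and only if $\gamma(v,0+)=0$.

Fix $v_0\in J$ and a supporting line of $\varphi$ at $v_0$. We translate $v$ so that $v_0=0$, and subtract from $u$ the affine function which defines this line. This real change of coordinates preserves $\partial_u$ and the description \eqref{E} of $\cE$. Now $\varphi\le\varphi(0)=0$. There is $0<R_0\le1$, independent of $v_0$, such that $\{|u|\le R_0,\ |v|\le4R_0\}$ lies in our neighborhood. Suppose that positive numbers $R,\gamma,\ell,\delta$ satisfy
\begin{equation}\label{data}
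\ell\le R\le R_0,\qquad\delta\le R/8,\qquad\gamma\ge\gamma(0,R),\qquad\varphi\ge-\delta\ \text{ on }[-4\ell,4\ell].
\end{equation}
Let $\Sigma=\{u\in\CC:|\Im u|\ge\Re u+2\delta\}$. This is a sector of opening $3\pi/2$ with vertex $-2\delta$.

\begin{lemma}\label{est}
We have $\Sigma\times\{|v|<2\ell\}\subset\cE$. Moreover,
\begin{align}
|\rho(u,v)-\rho(-2\delta,v)|&\le C\gamma\sqrt{|u|}&&(u\in\Sigma,\ |u|\le R,\ v\in\CC,\ |v|\le\ell),\label{est1}\\
|r(v)-\rho(-2\delta,v)|&\le C\gamma\sqrt\delta&&(v\in\RR,\ |v|\le\ell).\label{est2}
\end{align}
\end{lemma}

\begin{proof}
Given $u\in\Sigma$, choose $\tau=\pm1$ with $\Re u+\tau\Im u\le-2\delta$. If $|v|<2\ell$ then $\varphi(\Re v+\tau\Im v)\ge-\delta$, so $(u,v)\in\cE$. Since $\Re F_j>0$, the Schwarz lemma in $v$ gives $\Phi(u,v)\le3\Phi(u,0)$ for $|v|\le\ell$. With \eqref{sector}, we get $\Phi(u,v)\le C\gamma|u|^{-1/2}$ in the range of \eqref{est1}. Integration along the segment from $-2\delta$ to $u$ proves \eqref{est1}.

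For real $|v|\le\ell$, let $s_0=\varphi(v)+2\delta\in[\delta,2\delta]$. If $s\le s_0$, then $\gamma(v,s)\le\sqrt{s_0}\,\Phi(-2\delta,v)\le C\gamma$. Integration in $s$ proves \eqref{est2}.
\end{proof}

\subsection{The key estimate}\label{sub key}

Lemma \ref{est} controls the variation of $\rho$ across the edge. We now use the dynamics to control its variation along the edge.

\begin{lemma}\label{key}
Assume \eqref{data}, and also $\sqrt\delta\le\gamma R/(12C_0)$. Then
\begin{align}
|r(v)-r(0)|&\le C\gamma\sqrt\delta&&(v\in\RR,\ |v|\le\ell/2),\label{key1}\\
|\rho(u,v)-r(0)|&\le C\gamma\sqrt{|u|}&&(u\in\Sigma,\ |u|\le R,\ v\in\CC,\ |v|\le\ell/2).\label{key2}
\end{align}
\end{lemma}

\begin{proof}
Let $h(v)=\Im\rho(-2\delta,v)$, and let $\langle|h|\rangle$ be the mean of $|h|$ on the circle $|v|=\ell$. By the Schwarz integral formula, $|\rho(-2\delta,v)-\rho(-2\delta,0)|\le C\langle|h|\rangle$ for $|v|\le\ell/2$. In view of Lemma \ref{est}, and since $|u|\ge\delta$ on $\Sigma$, it suffices to prove
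\begin{equation}\label{goal}
\langle|h|\rangle\le C\gamma\sqrt\delta .
\end{equation}

\emph{Step 1: two solutions with the same singularities.} Fix $x$ for which Lemma \ref{adm}(2) holds on $\cE$. Let $e_1,e_2$ be the standard basis of $\CC^2$, and put
$$\Psi_n^\pm=g\,T_n\begin{pmatrix}-m^\pm\\1\end{pmatrix}.$$
By the definition of $g$,
\begin{equation}\label{poly}
\Psi_n^+-\Psi_n^-=T_ne_1,\qquad e_2^{\,T}T_n^{-1}\Psi_n^\pm=g .
\end{equation}
By \eqref{inv} and Lemma \ref{adm}, locally uniformly on $\cE$,
\begin{equation}\label{growth}
\norm{\Psi_n^\pm}\le e^{n(\mp\Im\rho+o(1))},\qquad\norm{T_n^{-1}}=\norm{T_n}\le e^{n(|\Im\rho|+o(1))}.
\end{equation}

\emph{Step 2: their Laplace transforms.} Let $\Gamma\subset\partial\Sigma$ be the contour
$$u=-2\delta+s(1\pm i),\qquad0\le s\le R/2,$$
oriented upwards. It lies in $|u|\le R$, and $\Re u\ge R/4$ at its endpoints. Put $M=\gamma/\sqrt\delta$, so that $MR/4\ge3C_0$. Fix a real $v_1$ with $|v_1|\le\ell/2$. For $y>0$ let $n=\lfloor y/M\rfloor$, and define
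$$I_y^\pm(v)=\int_\Gamma e^{-yu}\,e_2^{\,T}\,T_n(u,v_1)^{-1}\,\Psi_n^\pm(u,v)\,du .$$
These functions are holomorphic for $|v|<2\ell$. We estimate them for $|v|=\ell$ as $y\to\infty$, with all the other data fixed.

Since $h(v_1)=0$, estimate \eqref{est1} bounds both $|\Im\rho(u,v_1)|$ and $|\Im\rho(u,v)-h(v)|$ on $\Gamma$ by $C\gamma\sqrt{|u|}$. Also, on $\Gamma$,
$$2C\gamma\sqrt{|u|}-M\Re u\le\gamma\sqrt\delta\,\Big(2C\sqrt{2+2s/\delta}+2-s/\delta\Big)\le C_1\gamma\sqrt\delta,$$
where $C_1$ depends only on $C$. So \eqref{growth} gives
$$|I_y^\pm(v)|\le\exp\Big(n\big(\mp h(v)+C_1\gamma\sqrt\delta+o(1)\big)\Big).$$
On the other hand, by \eqref{poly} the integrand of $I_y^+-I_y^-$ is holomorphic on the whole disc $|u|\le R$. We may therefore replace $\Gamma$ by the vertical segment which joins its endpoints. By \eqref{C0},
$$|I_y^+(v)-I_y^-(v)|\le e^{n(2C_0-MR/4+o(1))}\le e^{n(-|h(v)|+o(1))},$$
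because $|h(v)|=L(-2\delta,v)\le C_0$. We use the bound on $I_y^+$ where $h\ge0$, and the bounds on $I_y^-$ and on the difference where $h<0$. This gives, uniformly on the circle,
$$|I_y^+(v)|\le\exp\Big(n\big(-|h(v)|+C_1\gamma\sqrt\delta+o(1)\big)\Big).$$
Now $\log|I_y^+|$ is subharmonic, and the Poisson kernel at $v_1$ is at least $1/3$. Evaluating $I^+_y(v_1)$ by \eqref{poly}, we obtain
\begin{equation}\label{decay}
\limsup_{y\to\infty}\frac My\log\Big|\int_\Gamma e^{-yu}g(u,v_1,x)\,du\Big|\le-\frac13\langle|h|\rangle+C_1\gamma\sqrt\delta .
\end{equation}

\emph{Step 3: removing the singularity.} Suppose that the right side of \eqref{decay} is negative. Then the integral is $O(e^{-\kappa y})$, where $\kappa>0$ depends neither on $x$ nor on $v_1$. For $\Re\xi<-2\delta$,
$$\int_\Gamma\frac{g(u,v_1,x)}{u-\xi}\,du=\int_0^\infty e^{y\xi}\int_\Gamma e^{-yu}g(u,v_1,x)\,du\,dy,$$
and the right side is holomorphic for $\Re\xi<\kappa$. Let $\Delta$ be the disc $|u+2\delta|<R/\sqrt2$. The boundary of $\Sigma\cap\Delta$ consists of $\Gamma$ and an arc of $\partial\Delta$. In Cauchy's formula for $g(\cdot,v_1,x)$ on $\Sigma\cap\Delta$, the contribution of the arc is holomorphic on all of $\Delta$. Hence $g(\cdot,v_1,x)$ continues holomorphically to the convex set $\Delta'=\Delta\cap\{\Re u<\kappa\}$, which contains $0$.

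The continuation agrees with $g$ on the connected set $\Delta'\setminus[\varphi(v_1),\infty)$, so it takes values in $\HH$. By the Schwarz lemma it is locally bounded, uniformly in $x$. By Lemma \ref{adm}(4), $\partial_u\rho(\cdot,v_1)$ and then $\rho(\cdot,v_1)$ continue to $\Delta'$. The latter is real to the left of $\varphi(v_1)$, hence on all of $\Delta'\cap\RR$. The subharmonic functions $L(\cdot,v_1)$ and $|\Im\rho(\cdot,v_1)|$ agree off the real axis, so they agree on $\Delta'$.

Thus $L=0$ on $(\Delta'\cap\RR)\times[-\ell/2,\ell/2]$. The origin then belongs to $\Omega$, which contradicts Lemma \ref{convex}. So the right side of \eqref{decay} is non-negative, and \eqref{goal} follows.
\end{proof}

\subsection{Proof of Theorem \ref{flux}}

\subsubsection{Absolute continuity}
Let $\nu$ be the sum of the positive measure $-\varphi''$ and Lebesgue measure. For small $s>0$, apply \eqref{key1} at each $v_0\in J$ with
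$$R=R_0,\qquad\gamma=\sup_J\gamma(\cdot,R_0),\qquad\ell=2s,\qquad\delta=8s\,\nu([v_0-8s,v_0+8s]).$$
The hypotheses hold for small $s$, uniformly in $v_0$. We get
$$|r(v_0+s)-r(v_0)|^2\le Cs\,\nu([v_0-8s,v_0+8s]).$$
The integral of the right side over $v_0\in J$ is $O(s^2)$. So the continuous function $r$ belongs to $W^{1,2}(J)$, and it remains to prove that $r'=0$ almost everywhere.

Almost every $v_0\in J$ has the following properties, in the coordinates centered at $v_0$.
\begin{enumerate}
\item[(a)] The derivative $\beta=r'(0)$ exists.
\item[(b)] $\varphi(v)=-Kv^2+o(v^2)$ for some $K\ge0$.
\item[(c)] $0$ is a density point of a set $G\ni0$ such that $b|_G$ is continuous and the limit \eqref{b} is uniform on $G$.
\end{enumerate}
Here (b) holds by concavity, and (c) by the theorems of Lusin and Egorov. Fix such a point. By (b), for any $R\le R_0$ and all small $\ell$, Lemma \ref{key} applies with
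\begin{equation}\label{choice}
\gamma=\gamma(0,R),\qquad\delta=16(K+1)\ell^2 .
\end{equation}

\subsubsection{The case $b(0)=0$}
Letting $\ell\to0$ in \eqref{key1} gives $|\beta|\le C\sqrt{K+1}\,\gamma(0,R)$, with $C$ independent of $R$. Since $\gamma(0,0+)=0$, we get $\beta=0$.

\subsubsection{The case $b:=b(0)>0$}
From here on, constants may depend on $v_0$. Put
$$\rho_\epsilon(u,v)=\frac{\rho(\epsilon^2u,\epsilon v)-r(0)}{\epsilon}.$$
Let $\cE_0$ be the domain obtained from $B_0=\{u<-Kv^2\}$ by formula \eqref{E}. By (b), $\rho_\epsilon$ is defined on any given compact subset of $\cE_0$ when $\epsilon$ is small.

The family $\rho_\epsilon$ is locally bounded on $\cE_0$. Indeed, the functions $\epsilon F_j(\epsilon^2u,\epsilon v)$ have positive real part and are bounded at $(-1,0)$, so $\partial_u\rho_\epsilon$ is locally bounded. Next, given $\ell'>0$, use \eqref{key2} with $R=R_0$, $\ell=2\epsilon\ell'$ and \eqref{choice}. For some $a>0$ depending on $\ell'$, and all small $\epsilon$, this gives
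\begin{equation}\label{scaled}
|\rho_\epsilon(u,v)|\le C\sqrt{|u|}\qquad\text{if }\ |\Im u|\ge\Re u+a,\quad|u|\le R_0\epsilon^{-2},\quad|v|\le\ell' .
\end{equation}
Any point of $\cE_0$ can be moved into such a region, inside $\cE_0$, by decreasing $\Re u$. This proves the local bound.

For $(u,v)\in B_0$, property (c) lets us choose $v_\epsilon\to v$ with $\epsilon v_\epsilon\in G$. By (a), (b) and (c), $\rho_\epsilon(u,v_\epsilon)$ tends to
$$\rho_0(u,v)=\beta v-b\sqrt{-Kv^2-u}.$$
By normality and the identity theorem, $\rho_\epsilon$ converges on $\cE_0$ to the analytic continuation of $\rho_0$.

Suppose that $\beta\ne0$, and fix $v=i\operatorname{sign}\beta$. The slice of $\cE_0$ at this $v$ is the complement of
$$\Pi=\{u:\Re u\ge0,\ (\Im u)^2\le4K\Re u\}.$$
The functions $L_\epsilon(u)=\epsilon^{-1}L(\epsilon^2u,\epsilon v)$ are non-negative and subharmonic on the whole disc $|u|\le R_0\epsilon^{-2}$. By Lemma \ref{adm}(3), outside $\Pi$ they converge to
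\begin{equation}\label{limit}
\big|\,|\beta|-b\Im\sqrt{K-u}\,\big|,
\end{equation}
with the principal square root.

We claim that $L_\epsilon\le C(1+\sqrt{|u|})$ on the whole disc. In the region of \eqref{scaled}, with $\ell'=1$, this is known. On the boundary circle it follows from \eqref{C0}. In the rest of the disc we have $|\arg(u+a)|<\pi/4$, and the claim follows by comparison with the harmonic function $C(1+\Re\sqrt{u+a})$. Hence a subsequence of $L_\epsilon$ converges in $L^1_{\rm loc}$ to a subharmonic function $L_0$ on $\CC$. It satisfies the same bound, and equals \eqref{limit} outside $\Pi$.

Write $u=K+k^2$ with $\Re k>0$. Then $\Pi$ corresponds to $|\Im k|\le\sqrt K$. The function
$$\Xi(k)=L_0(K+k^2)-b\Re k$$
is subharmonic and grows at most linearly. By \eqref{limit}, for $\Re k\ge|\beta|/b$,
$$\Xi(k)=|\beta|\quad\text{if }\Im k>\sqrt K,\qquad\qquad\Xi(k)=-|\beta|\quad\text{if }\Im k<-\sqrt K .$$
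Let $Y=\sqrt K+2$. The Phragm\'en--Lindel\"of principle in the half strip $\Re k\ge|\beta|/b$, $|\Im k|\le Y$ gives
$$\Xi(k)\le|\beta|\,\frac{\Im k}Y+C\Re e^{-\pi k/(4Y)} .$$
Taking $\Im k=Y-1$ and $\Re k\to\infty$, we get $|\beta|\le|\beta|(Y-1)/Y$, which is absurd. So $\beta=0$, and Theorem \ref{flux} is proved. \qed

\section{The proof of Theorem \ref{bands}}\label{sec bands}

\subsection{The components of $\Omega$}

We keep the general weight $W$. Let $I=(E_-,E_+)$ be a component of a slice $\{E:(E,\lambda)\in\Omega\}$. On $I$ we have $\partial_E\rho=\int W/(2\Im m^+)\,d\mu$. By \eqref{ric}, $\Im m^+(x)\cdot\Im m^+(fx)\le1$ there. It follows that
$$\partial_E\rho\ge\tfrac12\,\mu\{W=W\circ f=1\}>0 .$$
Since $0<\rho<\pi$, the length $|I|$ is bounded by a constant independent of $\lambda$.

Let $\rho_-<\rho_+$ be the limits of $\rho$ at the ends of $I$, let $\mathfrak n=(\rho_+-\rho_-)/\pi$, and let $E_0$ be the midpoint of $I$. The positive harmonic function $\Re\partial_E\rho$ on $\HH$ dominates the Poisson integral of its values on $I$. So for $y>0$,
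\begin{equation}\label{poisson}
\partial_yL(E_0+iy,\lambda)=\int W\Im g(E_0+iy,\lambda,x)\,d\mu(x)\ \ge\ \frac{\mathfrak n\,y}{y^2+|I|^2}.
\end{equation}
Integration over $0<y<1$ gives
\begin{equation}\label{width}
L(E_0+i,\lambda)\ge\frac{\mathfrak n}2\log\big(1+|I|^{-2}\big).
\end{equation}

By a \emph{band} over an open interval $\Lambda$ we mean a pair of $1$-Lipschitz functions $E_-<E_+$ on $\Lambda$ such that each $(E_-(\lambda),E_+(\lambda))$ is a component of the slice of $\Omega$, and the limits $\rho_\pm$ do not depend on $\lambda$. We use the same word for the region between the two graphs.

\begin{lemma}\label{global}
Every connected component of $\Omega$ is a band over $\RR$.
\end{lemma}

\begin{proof}
Let $q\in\Omega$ have coupling $\lambda_0$, and let $p$ be the upper end of the component of $q$ in its slice. By Lemma \ref{cone}, $\zeta(p)\in\partial B\cap\{\zeta<0\}$. In the original coordinates, $B$ is a union of rectangles with lower vertex $q$. So for $\lambda$ near $\lambda_0$ its slice is an interval which begins near $q$ and ends at a point $E_+(\lambda)$, where $E_+$ is $1$-Lipschitz. By Lemma \ref{convex} this endpoint is not in $\Omega$. By Theorem \ref{flux}, the limit of $\rho$ there does not depend on $\lambda$. The substitution $(E,\lambda,U)\mapsto(-E,-\lambda,-U)$ preserves $L$ and replaces $\rho$ by $\pi-\rho$ on $\Omega$, so the same holds at the lower end. Thus every point of $\Omega$ lies in a band.

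If two bands meet, they agree on the intersection of their intervals, because the set of $\lambda$ where they agree is open and closed. So $q$ lies in a maximal band. Suppose that its interval has a finite endpoint $\lambda_*$. The functions $E_\pm$ have limits at $\lambda_*$. These are distinct by \eqref{width}, because $\mathfrak n$ is constant. Apply Lemma \ref{cone} to closed segments in the slices of the band near $\lambda_*$. The resulting rectangles cover the open segment between the two limits, which therefore lies in $\Omega$. A band through one of its points extends the maximal band, a contradiction.

So the maximal band is defined over $\RR$. It is open and connected, and its boundary is disjoint from $\Omega$. Hence it is a component of $\Omega$.
\end{proof}

\subsection{Large coupling}

Fix a band over $\RR$, with midpoint $E_0(\lambda)$. The ratio $E_0(\lambda)/\lambda$ is bounded as $\lambda\to+\infty$.

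\begin{lemma}\label{atom}
Assume that for every $y>0$ and almost every $x$ with $W(x)=1$,
\begin{equation}\label{bdd}
m^+(z,x)\ \text{ and }\ 1/m^-(z,f^{-1}x)\ \text{ are bounded on }\{\Im E=y,\ \lambda\in\RR\}.
\end{equation}
Then every limit point $c$ of $E_0(\lambda)/\lambda$ as $\lambda\to+\infty$ satisfies $\mu\{W=1,\ V=c\}\ge\mathfrak n$.
\end{lemma}

\begin{proof}
Let $\lambda\to+\infty$ along a sequence with $E_0(\lambda)/\lambda\to c$, and take $E=E_0(\lambda)+iy$. By \eqref{ric},
$$-1/g(z,x)=t(z,x)+m^+(z,x)+1/m^-(z,f^{-1}x).$$
If $W(x)=1$, the right side has imaginary part at least $y$, so $y|g|\le1$. If also $V(x)\ne c$, then $|t|\to\infty$, and $g\to0$ by \eqref{bdd}. Multiply \eqref{poisson} by $y$ and use dominated convergence. Since $|I|\le C$, we get
$$\frac{\mathfrak n\,y^2}{y^2+C^2}\le\mu\{W=1,\ V=c\}.$$
Now let $y\to\infty$.
\end{proof}

\subsection{End of the proof}

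Let $W=1$. Then $\rho=\pi N$ on $\Omega$, and $N$ is continuous in $E$. So Lemma \ref{global} gives the first assertion of Theorem \ref{bands} and statement (1), with $N_+-N_-=\mathfrak n$.

By \eqref{ric}, both quantities in \eqref{bdd} have modulus at most $1/y$, so Lemma \ref{atom} applies. The limit points of $E_0(\lambda)/\lambda$ form an interval, and each of them is an atom of mass at least $\mathfrak n$. So there is only one. Since $E_+-E_-$ is bounded, (2) follows.

For (3), let $\lambda$ be large. At the energy $E_0+i$, equation \eqref{ric} gives $|m^+|\le1$ and $\Im m^+\ge|m^+|^2\ge(C\lambda)^{-2}$. By \eqref{width} we have $|I|\ge\lambda^{-C}$, so the hyperbolic distance from $E_0$ to $E_0+i$ in $D_I$ is at most $C\log\lambda$. By the Schwarz lemma, $m^+(E_0,\lambda,x)$ is within hyperbolic distance $C\log\lambda$ of $i$, for almost every $x$. By \eqref{inv}, the real matrix $T_n(E_0,\lambda,x)$ acts as a M\"obius map sending $-m^+(x)$ to $-m^+(f^nx)$. Therefore $\norm{T_n}\le\lambda^{C}$, with $C$ independent of $n$ and $x$.

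Now suppose that $V(f^kx)\ne c$ for $1\le k\le n$. As $\lambda\to+\infty$, the upper left entry of $T_n(E_0(\lambda),\lambda,x)$ is asymptotic to $\lambda^n\prod_{k=1}^n(c-V(f^kx))$. Hence $n\le C$. \qed

\section{Proof of the remaining results}\label{sec rest}

\subsection{Proof of Theorem \ref{mainsch}}
If $V$ is diffuse, then $\Omega=\emptyset$ by Theorem \ref{bands}(2). Apply \eqref{qe}. \qed

\subsection{Proof of Theorem \ref{main}}
We first write $A=S(t_6)S(t_5)S(t_4)S(t_3)$ with bounded measurable real functions $t_j$. Choose $t_3=\pm1$ so that $A'=AS(t_3)^{-1}$ satisfies
$$|A'_{22}|=|A_{21}+t_3A_{22}|=|A_{21}|+|A_{22}|\ge1/\norm A .$$
A direct multiplication shows that we may then take
$$t_4=-\frac{A'_{21}+1}{A'_{22}},\qquad t_5=-A'_{22},\qquad t_6=\frac{A'_{12}-1}{A'_{22}}.$$
Consider the ergodic tower $X\times\{1,\dots,6\}$, in which $(x,j)\mapsto(x,j+1)$ for $j<6$ and $(x,6)\mapsto(fx,1)$. Put $V(x,j)=V(x)$. Let $W=1$ and $U=0$ on the levels $j=1,2$, and let $W=0$ and $U=-t_j$ on the levels $j\ge3$. Then \eqref{W} holds. The product of the matrices $S(t)$ along the column over $x$ is $-A(x)P(E-\lambda V(x))$. So the exponent in Theorem \ref{main} is $6L(E,\lambda)$.

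We check \eqref{bdd}. Let $\Delta_y$ be the closed disc with diameter $[0,i/y]$; it meets $\RR$ only at $0$. Let $\Im E=y$ and $\lambda\in\RR$. By \eqref{ric}, the numbers
$$m^+(x,6),\qquad m^+(x,1),\qquad1/m^-(x,1),\qquad1/m^-(x,2)$$
lie in $\Delta_y$. It remains to bound $m^+(x,2)$ and $1/m^-(x,6)$. By \eqref{inv}, with $A=A(x)$, $s=m^+(x,6)$ and $s'=1/m^-(x,2)$,
$$m^+(x,2)=\frac{A_{12}+A_{22}s}{A_{11}+A_{21}s},\qquad\frac1{m^-(x,6)}=\frac{A_{22}s'-A_{21}}{A_{11}-A_{12}s'} .$$
Since $A$ is real and $A_{11}\ne0$, the denominators do not vanish on the compact set $\Delta_y$. This proves \eqref{bdd}.

As $V$ is diffuse, Lemmas \ref{global} and \ref{atom} show that $\Omega=\emptyset$. Apply \eqref{qe}. \qed

\subsection{Proof of Corollary \ref{cantor}}
The level sets of a non-constant analytic function on $\TT^d$ have measure zero, so Theorem \ref{mainsch} applies.

For an analytic potential and any frequency vector, $L$ is continuous in $E$ (Bourgain \cite{Bou}). So for quasi-every $\lambda$ the set $\{E:L(E,\lambda)=0\}$ is closed and nowhere dense. It contains the absolutely continuous spectrum by the Ishii--Pastur theorem. This proves (1).

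For (2) we use \cite[Theorem 1.2]{CCYZ}, a finitely differentiable version of Eliasson's theorem \cite{El}. It states that if $\alpha$ is Diophantine, $V\in C^k$ with $k$ large, and $|\lambda|<\lambda_0$, then for every $E$ the closure of the conjugacy class of the cocycle contains a constant matrix. If this matrix is hyperbolic, the cocycle is uniformly hyperbolic, and $E$ is not in the spectrum by Johnson's theorem. Otherwise $L(E,\lambda)=0$ by upper semicontinuity. Thus $L$ vanishes on the spectrum. By Theorem \ref{mainsch}, the spectrum has empty interior for quasi-every $\lambda\in(-\lambda_0,\lambda_0)$. It is compact and has no isolated points, so it is a Cantor set. \qed

\end{document}
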